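\documentclass[aps,prl,amsmath,amssymb,twocolumn,10pt]{revtex4-1}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\dr}{{\rm dr}}
\newcommand{\ceff}{c^{\rm eff}}
\newcommand{\veff}{v^{\rm eff}}
\newcommand{\X}{{\bf X}}
\newcommand{\En}{{\cal E}}
\newcommand{\av}[1]{\langle #1\rangle}
\def\be{\begin{equation}}
\def\ee{\end{equation}}

\begin{document}
\title{Kinetic equations for KPII soliton gases from exact multi-soliton solutions,\\ with and without resonances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the kinetic theory of two-dimensional soliton gases from the exact multi-soliton solutions of the Kadomtsev--Petviashvili II (KPII) equation. Every regular line-soliton solution, resonant or not, is shown to be described by a closed kinetic system with an explicit collision term for Miles resonances, with an error bound that is uniform in space and time. We then determine the limit of infinitely many solitons. For non-resonant gases we prove the recently conjectured collisionless kinetic equations, with no smallness condition on density or time, and a central limit theorem for the wave field. The Korteweg--de Vries soliton gas is a special case. We also show that a non-resonant gas must have its spectrum on curves, and that its density of states can be negative.
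\end{abstract}
\maketitle

A soliton gas (SG) is a nonlinear wave field made of so many solitons that it is best described by their density of states (DOS). The kinetic equation for the DOS was found by Zakharov for a rarefied Korteweg--de Vries (KdV) gas \cite{zakharov} and by El for a dense one \cite{el}. Equations of the same form govern integrable many-body systems in generalized hydrodynamics (GHD) \cite{ghd}. Theory and experiments are reviewed in \cite{review}.

The standard derivations rely on modulation theory or on a collision rate ansatz, and proofs are scarce. Rigorous results exist for the box-ball system \cite{croydon}, for the Toda lattice in equilibrium \cite{aggarwal}, and for a trial soliton crossing a special deterministic modified KdV gas \cite{girotti}. For KdV, Doyon \cite{doyon} recently constructed soliton positions that reproduce the conserved densities, and Bonnemain \textit{et al.}\ \cite{bcsr} studied an exact microscopic DOS. Both works leave the proof of the kinetic equation open. A related line of research is the Lax--Levermore theory of zero-dispersion limits \cite{ll}. Quastel and Rodriguez \cite{qr} have extended it to general KdV data, in part through random multi-soliton solutions, and have obtained the weak limit of the Kadomtsev--Petviashvili II (KPII) equation with compactly supported data.

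In two dimensions, following a study of the stationary case \cite{stationary}, Biondini, Bonnemain, Doyon, El and Roberti \cite{source} proposed kinetic equations for a non-stationary gas of KPII line solitons. They postulated the collision rate ansatz, excluded resonant interactions, and tested the predictions numerically. Among the problems they left open are a derivation from $N$-soliton solutions, a kinetic description of Miles resonances \cite{miles}, and the theory of correlations.

In this Letter we derive a kinetic system that includes resonances and applies to all regular line-soliton solutions of KPII (Theorem~1). We then find the hydrodynamic limit of these solutions (Theorem~2). For non-resonant gases we prove the equations of \cite{source} and obtain the fluctuations around them (Theorem~3). Two examples illustrate effects absent from the earlier theory. The proofs are in the End Matter.

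\medskip
\paragraph{Line solitons and resonances.}
The KPII equation is
\be
(u_t+6uu_x+u_{xxx})_x+u_{yy}=0 .
\ee
Take phase parameters $k_1<\dots<k_M$ and a real $N\times M$ matrix $G$ of rank $N<M$ whose maximal minors $G_I$ are non-negative. Then $u=2\partial_x^2\log\tau$ is a solution, where
\be\label{tau}
\tau=\sum_{|I|=N}G_I\prod_{i<j\in I}(k_j-k_i)\,\prod_{i\in I}\e^{\theta(k_i)}
\ee
and $\theta(k)=kx+\sqrt3k^2y-4k^3t$. These are the regular line-soliton solutions, and they include all the resonant webs \cite{bk,kodama,kw}. We encode the set $I$ by its indicator vector $s\in\{0,1\}^M$, and write $\av{\cdot}$ for the average over $I$ with weights proportional to the terms of \eqref{tau}.

A line soliton exchanges two phase parameters $q<p$. Its amplitude parameter, slope and velocity are
\be
a=\tfrac12(p-q),\quad c=-\sqrt3\,(p+q),\quad v=4a^2+c^2 .
\ee
The position shift for $\lambda=(q,p)$ and $\lambda'=(q',p')$ is \cite{biondini}
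\be\label{shift}
\varphi(\lambda,\lambda')=\frac{\log|A|}{2a},\qquad
A=\frac{(p-p')(q-q')}{(p-q')(q-p')} .
\ee
With $\varphi$ also denoting the integral operator with this kernel, the equations proposed in \cite{source} for the DOS $\rho$ are
\begin{subequations}\label{kin}
\begin{gather}
\partial_y\rho+\partial_x(\ceff\rho)=0,\quad
\partial_t\rho+\partial_x(\veff\rho)=0,\label{kina}\\
\partial_t(\ceff\rho)=\partial_y(\veff\rho),\label{kinb}\\
(1+\varphi\rho)f^{\rm eff}=f+\varphi(f^{\rm eff}\rho),\quad f=c,v .\label{eos}
\end{gather}
\end{subequations}

They are meant for a \textit{non-resonant} set $\Gamma$ of solitons, one in which no two pairs interlace as $q<q'<p<p'$. This is a severe restriction. The intervals $(q,p)$ in $\Gamma$ that contain a given rational number are nested, so they satisfy $|c-c'|\le2\sqrt3\,|a-a'|$. Hence \textit{$\Gamma$ lies on countably many Lipschitz curves of the $(a,c)$ plane}. Any gas whose amplitudes and slopes have a two-dimensional density is therefore resonant.

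\medskip
\paragraph{Kinetic equations with a collision term.}
Let $D=k_M-k_1$ and
\be
r_i=\tfrac12\min_{j\ne i}|k_i-k_j|,\quad R_i=\log\frac D{r_i},\quad R=\sum_iR_i .
\ee
Define the matrix $L_{ij}=-\log|k_i-k_j|$ for $i\neq j$, with $L_{ii}=-\log r_i$. Each pair $i<j$ is a possible soliton $\alpha=[i,j]$, also written $[j,i]$, with $q=k_i$ and $p=k_j$. Let $e_\alpha=e_j-e_i$ be the difference of the corresponding unit vectors, and set
\be
\varphi_{\alpha\alpha'}=-e_\alpha\cdot Le_{\alpha'}/(2a_\alpha).
\ee
This equals \eqref{shift} unless the two solitons share a phase, in which case \eqref{shift} diverges.

The unknowns of the kinetic system are real \textit{amplitudes} $P_{ij}=P_{ji}$, $i\ne j$. They determine an occupation function, a dressing operation and a DOS by
\be\label{dress}
n_\alpha=4a_\alpha P_\alpha^2,\quad f^\dr=(1-\varphi n)^{-1}f,\quad \rho=n1^\dr .
\ee
The inverse exists for every $n\ge0$. With $f^{\rm eff}=f^\dr/1^\dr$, the equation of state \eqref{eos} holds identically, because $1^\dr=1+\varphi\rho$. Where $1^\dr$ vanishes, $f^{\rm eff}\rho$ is read as $nf^\dr$ and $(1+\varphi\rho)f^{\rm eff}$ as $f^\dr$.

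The amplitudes evolve according to
\be\label{amp}
a_{ij}\big(1^\dr_{ij}\partial_t+v^\dr_{ij}\partial_x\big)P_{ij}
=\sum_{l\ne i,j}W_{ilj}P_{il}P_{lj},
\ee
where
\be
W_{ilj}=(k_l-k_i)(k_j-k_l)\big(v^\dr_{il}1^\dr_{lj}-1^\dr_{il}v^\dr_{lj}\big).
\ee
This is a closed system. It has the form of the resonant wave interaction equations \cite{zm}, with dressed coefficients. The accompanying balance law for the DOS is
\be\label{bal}
\partial_t\rho_{ij}+\partial_x(\veff_{ij}\rho_{ij})
=8\sum_{l\ne i,j}W_{ilj}P_{ij}P_{il}P_{lj}.
\ee
The equations in $y$ follow on replacing $(t,v)$ by $(y,c)$. The coefficient $W_{ilj}$ is totally antisymmetric. For $i<l<j$, what $[i,j]$ gains is thus lost by both $[i,l]$ and $[l,j]$, as in a Miles resonance.

\smallskip
\textbf{Theorem 1.} \textit{For every solution \eqref{tau} there are real-analytic amplitudes $P_{ij}(x,y,t)$, constructed in \eqref{proj} and \eqref{mf} below, that solve \eqref{amp}, \eqref{bal} and their $y$ counterparts on $\mathbb R^3$, and for which}
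\be\label{main}
u=\sum_\alpha4a_\alpha\rho_\alpha+\partial_x^2\varepsilon,\qquad
|\varepsilon|\le4\sum_i\chi_iR_i\le4R .
\ee
\textit{Here $\chi_i=(\sum_{j\ne i}P_{ij}^2)^{1/4}$. For the non-resonant $N$-soliton solutions \eqref{hirota} the collision terms vanish identically and all of \eqref{kin} holds.}
\smallskip

If the gaps between the $k_i$ are at least $DM^{-C}$, then $R=O(M\log M)$. Averaging over a smooth window of length $\ell$ in $x$ reduces the last term of \eqref{main} to $O(M\log M/\ell^2)$. The kinetic system therefore gives the averaged field on all scales $\ell\gg\sqrt{M\log M}$, at every place and time, whereas a gas of finite density has a width of order $M$.

\medskip
\paragraph{Hydrodynamic limit.}
Now let $N\to\infty$ with $(x,y,t)=N\X$ and $\X=(X,Y,T)$. We call a compactly supported finite measure \textit{regular} if its total variation on any disc of radius $r$ is at most $Cr^\gamma$, for some $C$ and $\gamma\in(0,1]$. Its logarithmic potential and energy are
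\[
U\mu(k)=-\!\int\!\log|k-k'|\,\dd\mu(k'),\quad \En(\mu)=\int U\mu\,\dd\mu .
\]
We assume that the $k_i$ stay in a compact interval $K$ and do not cluster, in the sense that
\be\label{H}
\lim_{\epsilon\to0}\limsup_{N\to\infty}\frac1{N^2}\sum_{i\ne j}\log^+\frac{\epsilon}{|k_i-k_j|}=0 .
\ee
Normalize $G$ by $\max_IG_I=1$, and for $g\in C(K)$ put
\be
\Phi_N(g)=\max_I\Big[\frac{\log G_I}{N^2}+\frac1N\sum_{i\in I}g(k_i)\Big].
\ee
This functional does not depend on $\X$, and it takes the place of the distribution of impact parameters. It is convex, 1-Lipschitz and zero at $g=0$. Hence it always converges pointwise along a subsequence.

\smallskip
\textbf{Theorem 2.} \textit{Assume \eqref{H}, that $N^{-1}\sum_i\delta_{k_i}$ tends weakly to a regular measure $\kappa$, and that $\Phi_N\to\Phi$. For each $\X$ there is a unique probability measure $\sigma\le\kappa$ such that}
\be\label{hydro}
\sigma\in\partial\Phi(h),\qquad h=\theta(\,\cdot\,;\X)-U\sigma ,
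\ee
\textit{meaning that $\Phi(g)\ge\Phi(h)+\int(g-h)\dd\sigma$ for all $g\in C(K)$. At the point $N\X$,}
\[
\frac{\log\tau}{N^2}\to\Phi(h)+\tfrac12\En(\sigma),\qquad
\frac1N\sum_i\av{s_i}\delta_{k_i}\to\sigma .
\]
\textit{The field $u(N\X)$ tends to $\bar u=2\partial_X\!\int k\,\dd\sigma$ in distributions, and $0\le\bar u\le|K|^2/4$.}
\smallskip

Lax--Levermore arguments \cite{ll,dm,qr} start from a product formula for the terms of $\tau$. No such formula for $G_I$ is needed here, so arbitrary resonant webs are allowed. The bound $|K|^2/4$ is the height of the genus zero KdV condensate \cite{condensate} with the same spectral width. Neither obliqueness nor resonance can raise the mean field above it.

\medskip
\paragraph{Non-resonant gases.}
Let $\Gamma$ be a compact non-resonant set of pairs $q<p$. Take solitons $\lambda_1,\dots,\lambda_N\in\Gamma$ with $2N$ distinct endpoints and with impact parameters $Nz_j$. Up to a factor that does not affect $u$, their tau function \eqref{tau} is
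\be\label{hirota}
\tau=\sum_{b\in\{0,1\}^N}\e^{\sum_jb_j\xi_j}\prod_{j<l}A_{jl}^{b_jb_l},
\ee
with $\xi_j=2a_j(x-c_jy-v_jt-Nz_j)$. The average $\av{b_j}$ goes from 0 to 1 as $x$ traverses the line, and $u=\sum_j4a_j\partial_x\av{b_j}$. The exact DOS and its fluxes are therefore
\be\label{exact}
(\rho_N,J^y_N,J^t_N)=\sum_j\delta_{\lambda_j}\,(\partial_x,-\partial_y,-\partial_t)\av{b_j}.
\ee
For KdV, $\partial_x\av{b_j}$ is the normalized squared eigenfunction, so $\rho_N$ is the microscopic DOS of \cite{bcsr}.

Let $\beta$ be a finite positive measure on $\Gamma$ whose $q$ and $p$ marginals are regular, and let $\varphi$ act by integration against $\beta$. Let $n_0(\lambda,z)\ge0$ be continuous and compactly supported, with $\nu=n_0\,\dd\beta\,\dd z$ a probability measure. Consider the equation
\be\label{fix}
Z=X-cY-vT+\varphi w,\quad w(\lambda)=\!\int_{-\infty}^{Z(\lambda)}\!\!n_0(\lambda,z)\,\dd z .
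\ee

\smallskip
\textbf{Theorem 3.} \textit{Equation \eqref{fix} has a unique solution $Z(\cdot\,;\X)\in C(\Gamma)$, which is $C^1$ in $\X\in\mathbb R^3$. With $n=n_0(\lambda,Z)$, the functions $\rho=n1^\dr$, $\ceff$ and $\veff$ solve \eqref{kin} in the variables $\X$. They do so weakly in general, and classically if $\partial_zn_0$ is continuous.}

\textit{Suppose that $N^{-1}\sum_j\delta_{(\lambda_j,z_j)}\to\nu$ weakly and that \eqref{H} holds. Both are almost surely true for independent samples from $\nu$. Then, at the point $N\X$:}

\textit{(i) $(\rho_N,J_N^y,J_N^t)\to(\rho,\ceff\rho,\veff\rho)\,\beta$ and $u\to\bar u=\int4a\rho\,\dd\beta$, weakly in $\lambda$ and as distributions in $\X$.}

\textit{(ii) Add a trial soliton $\lambda_*$ with impact parameter $Nz_*$, which neither interlaces nor shares an endpoint with any pair in $\Gamma$. Then}
\be\label{trial}
\frac1N\log\frac{\av{b_*}}{1-\av{b_*}}\to2a_*[Z(\lambda_*;\X)-z_*],
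\ee
\textit{where $Z(\lambda_*;\X)$ is given by the first formula in \eqref{fix}.}

\textit{(iii) For independent samples and $\psi\in C_c^\infty(\mathbb R^3)$, the variable $\sqrt N\int\psi\,[u(N\X)-\bar u]\,\dd\X$ tends in law to a centered Gaussian. Its variance is the variance under $\nu$ of}
\be\label{clt}
H(\lambda,z)=4a\int\psi_{XX}\,[Z(\lambda;\X)-z]_+\,\dd\X .
\ee

Part (i) proves the conjecture of \cite{source} for these ensembles. For $q=-p$ it proves El's kinetic equation. Part (ii) places the trial soliton on the level set $Z=z_*$, whose slope and velocity are $\ceff$ and $\veff$. Part (iii) gives, by polarization, the covariance of the limiting fluctuation field at different places and times. A central limit theorem for random nonlinear Schr\"odinger solitons, in fixed regions of space-time, was proved in \cite{ggmn}.

Equation \eqref{fix} is the KPII version of the geometric solution of GHD \cite{dsy,hd}. H\"ubner and Doyon \cite{hd} solve such equations by contraction, which restricts the size of $n_0$. We use instead the positivity of the logarithmic energy, which was also exploited in \cite{ll,kt,doyon}. It survives in KPII even though the shifts take both signs.

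\medskip
\paragraph{Two examples.}
The first example checks the size of the collision term on the Y-shaped solution $G=(1,1,1)$. Here \eqref{proj} gives $P_{ij}=\sqrt{m_im_j}$, and at fixed $t$ Eq.~\eqref{mf} maps the $xy$-plane diffeomorphically onto the open triangle $m_i>0$, $m_1+m_2+m_3=1$. By \eqref{form}, the collision term of the $y$ balance law for $[1,3]$ is the 2-form $-2\,\dd m_2\wedge\dd m_3$. Its integral has modulus 1, so it counts exactly one Miles vertex.

The second example is a KdV gas with $\Gamma=\{(-a,a):1\le a\le2\}$, $\dd\beta=\dd a$, and a small constant DOS $\rho=\epsilon$ at $\X=0$. A trial soliton with $0<q<p<1$ has $c^\dr=c$ and, at that point,
\be\label{fold}
1^\dr=1-\frac{\epsilon}{p-q}\int_q^p\log\frac{4-k^2}{1-k^2}\,\dd k .
\ee
This is negative when $1-q^2<3\e^{-1/\epsilon}$, whereas $1^\dr=1$ outside the gas. Along the soliton $\dd Y/\dd X=1^\dr/c$ then changes sign. The soliton folds back and meets some lines of constant $Y$ at least three times. A dilute family of such solitons has $\rho<0$ (see the End Matter). The DOS in \eqref{kin} must thus be understood as a \textit{signed} count of crossings, while $n$ is always non-negative.

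\medskip
In conclusion, the collisionless equations \eqref{kin} are the large-$N$ limit of non-resonant KPII multi-soliton solutions. When resonances are present, the equation of state keeps its form and the continuity equations acquire the collision term \eqref{bal}.

Several questions remain. First, for resonant gases the limit $N\to\infty$ is established in the integrated form \eqref{hydro}. We have not shown that the densities $\rho_{ij}$ or the collision term converge separately. Second, distributions $\nu$ that are singular in $z$, such as those of condensates, are covered by Theorems~1 and~2 but not by Theorem~3. Third, our results concern averages of the field and do not determine the local wave statistics.

\section*{End Matter}

\paragraph{Logarithmic energy.}
A regular signed measure $\mu$ of total mass zero in the plane satisfies \cite{st}
\be\label{pos}
\En(\mu)=\frac1{2\pi}\int_{\mathbb R^2}|\nabla U\mu|^2\ge0,
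\ee
with equality only for $\mu=0$. For any regular $\mu$ the potential is H\"older continuous with exponent $\gamma'=\gamma/2$, as follows from $\log(1+r)\le r^{\gamma'}/\gamma'$. Replacing the kernel by its \textit{truncation} $-\log\max(|k-k'|,\epsilon)$ changes $U\mu$ by $O(\epsilon^\gamma)$, uniformly in $k$.

Following Onsager \cite{onsager}, spread a unit charge uniformly on the circle of radius $r_i$ about each $k_i$. The discs do not overlap, so the matrix of mutual energies is exactly $L$. By \eqref{pos}, $\|e\|^2=e\cdot Le$ defines a norm on vectors with zero sum. Moreover, for $f\in C^1_c(\mathbb R^2)$ and such a vector with $|e_i|\le1$,
\be\label{dual}
\Big|\sum_if(k_i)e_i\Big|\le\frac{\|\nabla f\|_2}{\sqrt{2\pi}}\,\|e\|+D\|\nabla f\|_\infty .
\ee
The first term bounds the integral of $f$ against the spread charges, by Cauchy--Schwarz. The second bounds the effect of spreading, because $\sum_ir_i\le D$.

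The dressing in \eqref{dress} is well defined. If $f=\varphi nf$, then $\sum_\alpha2a_\alpha n_\alpha f_\alpha^2=-\|\sum_\alpha n_\alpha f_\alpha e_\alpha\|^2$. Hence $nf=0$, and so $f=0$.

\medskip
\paragraph{Derivation of the kinetic system.}
For $\Theta\in\mathbb R^M$ let $B=G\,{\rm diag}(\e^{\Theta_i})$ and
\be\label{proj}
\Psi(\Theta)=\tfrac12\log\det BB^T,\quad P=B^T(BB^T)^{-1}B .
\ee
The matrix $P$ is an orthogonal projection of rank $N$, and $\partial\Psi/\partial\Theta_i=P_{ii}$. Differentiating and using $P^2=P$ gives
\be\label{dP}
\dd P_{ij}=\sum_lP_{il}P_{lj}\,(\dd\Theta_i+\dd\Theta_j-2\dd\Theta_l).
\ee
In particular $\Psi$ is convex, with Hessian $2\sum_\alpha P_\alpha^2e_\alpha e_\alpha^T$.

We determine $\Theta(x,y,t)$ from
\be\label{mf}
\Theta_i=\theta(k_i)+\tfrac12L_{ii}-(Lm)_i,\qquad m_i=P_{ii}(\Theta).
\ee
These equations play the role that the semiclassical Bethe equations have for KdV \cite{doyon}. To solve them, let the first define $\Theta$ as a function of $m$, and minimize
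\be
{\cal F}=\Psi(\Theta)+\tfrac12m\cdot Lm
\ee
on the hyperplane $\sum_im_i=N$. The Hessian there is at least $L$. There is thus a unique critical point, and it is real-analytic in $(x,y,t)$. Criticality means that $e\cdot L(m-\nabla\Psi)=0$ for all $e$ with zero sum. Since $m-\nabla\Psi$ itself has zero sum, this is equivalent to $m=\nabla\Psi$. From now on $\cal F$ denotes the minimum. It satisfies $\partial_x{\cal F}=\sum_ik_im_i$.

Put $Z_\alpha=e_\alpha\cdot\Theta/(2a_\alpha)$. The Hessian of $\Psi$ gives $\dd m=\sum_\alpha n_\alpha\dd Z_\alpha\,e_\alpha$. Inserting this in the differential of \eqref{mf} gives $\dd Z=\dd x-c\,\dd y-v\,\dd t+\varphi n\,\dd Z$, that is,
\be\label{dZ}
\dd Z=1^\dr\dd x-c^\dr\dd y-v^\dr\dd t .
\ee
Hence $\partial_xm=\sum_\alpha\rho_\alpha e_\alpha$ and
\be\label{Fxx}
2\partial_x^2{\cal F}=\sum_\alpha4a_\alpha\rho_\alpha .
\ee
Write $\Theta_{ij}=\Theta_j-\Theta_i=(k_j-k_i)Z_{ij}$. The bracket in \eqref{dP} is $\dd\Theta_{lj}-\dd\Theta_{il}$, and $\dd\Theta_{ij}=\dd\Theta_{il}+\dd\Theta_{lj}$. Therefore, for $i<j$,
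\begin{subequations}\label{form}
\begin{align}
\dd P_{ij}\wedge\dd\Theta_{ij}&=-2\sum_lP_{il}P_{lj}\,\dd\Theta_{il}\wedge\dd\Theta_{lj},\\
\dd(n_{ij}\dd Z_{ij})&=4P_{ij}\,\dd P_{ij}\wedge\dd\Theta_{ij}.
\end{align}
\end{subequations}
The form $-\dd\Theta_{il}\wedge\dd\Theta_{lj}$ is totally antisymmetric in $i,l,j$. By \eqref{dZ} its $\dd t\wedge\dd x$ coefficient is $W_{ilj}$. The $\dd t\wedge\dd x$ components of \eqref{form} are thus \eqref{amp} and \eqref{bal}, and the $\dd y\wedge\dd x$ components are their $y$ counterparts.

For a non-resonant family, order the solitons by $q_j$, and let $d_j$ be the number of pairs nested inside $\lambda_j$. Let row $j$ of $G$ have the entry 1 at $q_j$, the entry $(-1)^{d_j}g_j$ at $p_j$ with $g_j>0$, and zeros elsewhere (cf.\ \cite{kodama}). A nonzero minor selects $q_j$ ($b_j=0$) or $p_j$ ($b_j=1$) in each row. Selecting $p_j$ creates $d_j$ inversions, so $G_I=\prod_jg_j^{b_j}$. Dividing \eqref{tau} by its $b=0$ term gives \eqref{hirota}, with
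\[
\e^{-2a_jNz_j}=g_j\prod_{l\ne j}\frac{|p_j-q_l|}{|q_j-q_l|}.
\]
The rows have disjoint supports, so $P$ splits into $2\times2$ blocks and $P_{il}P_{lj}=0$ for distinct $i,l,j$. Then $\dd(n\,\dd Z)=0$, which is \eqref{kina} and \eqref{kinb}.

\medskip
\paragraph{The error bound.}
By the Cauchy--Binet formula, $\pi_I=G_I^2\e^{2s\cdot\Theta-2\Psi}=\det P_{II}$ is a probability distribution, the determinantal measure of $P$ \cite{lyons}. Differentiating $\Psi$ shows that under $\pi$ the vector $s$ has mean $m$ and covariance $\sum_\alpha P_\alpha^2e_\alpha e_\alpha^T$.

The logarithm of the Vandermonde product in \eqref{tau} is $\frac12\sum_iL_{ii}s_i-\frac12s\cdot Ls$. Completing the square with \eqref{mf}, and using $G_I\ge0$, we obtain the exact identity
\be\label{identity}
\tau=\e^{\cal F}\sum_I\sqrt{\pi_I}\;\e^{-\|s-m\|^2/2}.
\ee
For a lower bound, use $\sqrt{\pi_I}\ge\pi_I$, Jensen's inequality and $\|e_{[i,j]}\|^2\le R_i+R_j$:
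\be\label{lower}
\log\tau-{\cal F}\ge-\tfrac12\sum_\alpha P_\alpha^2\|e_\alpha\|^2\ge-\tfrac12\sum_i\chi_i^4R_i .
\ee

For an upper bound, Hadamard's inequality gives $\pi_I\le\prod_{i\in I}m_i$. Complementary minors of an orthogonal matrix agree up to sign, so $\pi_I$ is also the principal minor of $1-P$ on the complement of $I$. Hence $\pi_I\le\prod_{i\notin I}(1-m_i)$ as well. Taking the geometric mean of the two bounds,
\be\label{upper}
\sum_I\sqrt{\pi_I}\le\prod_i\big[m_i^{1/4}+(1-m_i)^{1/4}\big]\le\e^{2\sum_i\chi_iR_i}.
\ee
In the last step each factor is at most $1+2^{1/4}\chi_i$, because $\chi_i^4=m_i(1-m_i)$, and $2^{1/4}<2\log2\le2R_i$. Since $\chi_i\le1$, Eqs.~\eqref{Fxx} and \eqref{identity}--\eqref{upper} give \eqref{main} with $\varepsilon=2(\log\tau-{\cal F})$. This proves Theorem~1.

The same estimates give $\av{\e^{\|s-m\|^2/2}}\le\e^{3R}$. By Jensen's inequality $\av{\e^{\eta\|s-m\|^2/2}}\le\e^{3\eta R}$ for $0<\eta\le1$. Combine this with \eqref{dual} and $C\|e\|\le C^2/(2\eta)+\eta\|e\|^2/2$, and choose $\eta=R^{-1/2}$. With $f_i=f(k_i)$, the result is
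\be\label{conc}
\log\av{\e^{|f\cdot(s-m)|}}\le C_f\sqrt R ,
\ee
where $C_f$ depends only on $f$ and $K$.

\medskip
\paragraph{Proof of the hydrodynamic limit.}
For every $\epsilon>0$ we have $R_i\le\log^+(2D/\epsilon)+\log^+(\epsilon/2r_i)$. Since $M=O(N)$, condition \eqref{H} gives $R=o(N^2)$. The same holds for $\sum_i|L_{ii}|$.

Fix $\X$ and solve \eqref{mf} at $N\X$. Along a subsequence, $N^{-1}\sum_im_i\delta_{k_i}$ tends to a probability measure $\sigma\le\kappa$, which is regular. We claim that
\be\label{l1}
\frac1N\sum_i\Big|\frac{(Lm)_i}N-U\sigma(k_i)\Big|\to0 .
\ee
With the truncated kernel the potentials converge uniformly on $K$, by equicontinuity. The truncation error vanishes as $N\to\infty$ and then $\epsilon\to0$. For $Lm$ this follows from \eqref{H} and the bound on $\sum_i|L_{ii}|$, and for $U\sigma$ from regularity. This proves \eqref{l1}.

Consequently $N^{-2}m\cdot Lm\to\En(\sigma)$, and with $h=\theta-U\sigma$ we have $N^{-1}\sum_i|\Theta_i/N-h(k_i)|\to0$. The Cauchy--Binet sum has at most $2^M$ terms, so $N^{-2}\Psi(Ng)=\Phi_N(g)+O(1/N)$. As $0\le\partial\Psi/\partial\Theta_i\le1$, it follows that $N^{-2}\Psi(\Theta)\to\Phi(h)$. Dividing the convexity inequality $\Psi(Ng)\ge\Psi(\Theta)+m\cdot(Ng-\Theta)$ by $N^2$ now yields \eqref{hydro}.

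Let $\sigma$ and $\sigma'$ solve \eqref{hydro} at $\X$ and $\X'$, and put $\mu=\sigma'-\sigma$. Adding the two subgradient inequalities gives
\be\label{mono}
\En(\mu)\le\int[\theta(k;\X')-\theta(k;\X)]\,\dd\mu .
\ee
For $\X'=\X$ this proves uniqueness, and hence convergence of the whole sequence. The limit of $\log\tau$ follows from $|\log\tau-{\cal F}|\le2R$. That of $\av{s}$ follows from \eqref{conc} and Jensen's inequality. Since $u(N\X)=2\partial_XN^{-1}\sum_ik_i\av{s_i}$, dominated convergence gives the limit of $u$.

Write $K=[k_0-d,k_0+d]$. The measure with density $(k-k_0)/[\pi\sqrt{d^2-(k-k_0)^2}]$ has mass zero, potential $k-k_0$ on $K$, and energy $d^2/2$. For $\X'=\X+(\Delta,0,0)$ with $\Delta>0$, Cauchy--Schwarz and \eqref{mono} give
\[
\Big(\int k\,\dd\mu\Big)^2\le\frac{d^2}2\En(\mu)\le\frac{d^2\Delta}2\int k\,\dd\mu .
\]
Thus $0\le\int k\,\dd\mu\le d^2\Delta/2$, which is $0\le\bar u\le d^2$. This proves Theorem~2.

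\medskip
\paragraph{Solution of the collisionless equations.}
For bounded $f$ on $\Gamma$, let $\hat f$ be the $p$ marginal of $f\beta$ minus its $q$ marginal. It is regular and has mass zero. By \eqref{shift}, $2a\,\varphi f=U\hat f(q)-U\hat f(p)$. Hence $\varphi$ maps bounded sets of $C(\Gamma)$ to bounded sets of H\"older functions, so it is compact. Also
\be\label{neg}
\int2a\,f\,\varphi f\,\dd\beta=-\En(\hat f)\le0 .
\ee

In \eqref{fix}, $w$ is bounded independently of $Z$, so Schauder's theorem gives a solution. The differences between two solutions satisfy $\delta Z=\varphi\,\delta w$ and $\delta Z\,\delta w\ge0$. By \eqref{neg}, $\delta Z\,\delta w=0$ almost everywhere. Then $\delta w=0$ almost everywhere, and $\delta Z=0$.

The same argument shows that $1-\varphi n$ is injective on $C(\Gamma)$. It is therefore invertible, by the Fredholm alternative. The implicit function theorem makes $Z$ of class $C^1$ in $\X$, and $C^2$ if $\partial_zn_0$ is continuous. Differentiating \eqref{fix} gives \eqref{dZ} in the variables $\X$, whence
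\be\label{dw}
(\rho,\ceff\rho,\veff\rho)=(\partial_X,-\partial_Y,-\partial_T)\,w .
\ee
Equations \eqref{kina} and \eqref{kinb} state the equality of the mixed derivatives of $w$. Equation \eqref{eos} is the definition of the dressing.

\medskip
\paragraph{Convergence of the DOS.}
For independent samples the endpoints are almost surely distinct and the empirical measure converges to $\nu$. Condition \eqref{H} follows from the strong law for U-statistics, since the kernel has mean $O(\epsilon^\gamma)$.

Fix $\X$. Put $\Xi_j=2a_j[Z(\lambda_j)-z_j]$, and let $b^0_j=1$ if $\Xi_j>0$ and $b_j^0=0$ otherwise. By \eqref{fix}, the logarithm of the term $b$ of \eqref{hirota} at $N\X$ is
\be\label{split}
N\sum_jb_j\Xi_j-\tfrac12Q(b)+\tfrac12N^2\En(\hat w),
\ee
where
\begin{multline*}
Q(b)=-\sum_{j\ne l}b_jb_l\log A_{jl}\\
-2N\sum_jb_j[U\hat w(p_j)-U\hat w(q_j)]+N^2\En(\hat w).
\end{multline*}
This is the energy of $\sum_jb_j(\delta_{p_j}-\delta_{q_j})-N\hat w$ without the self-energies of the dipoles. It is a modulated energy in the sense of \cite{serfaty}.

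Spread the point charges on circles of radii $\min(r_i,N^{-1/\gamma'})$. The first sum is unchanged. The second term changes by $O(N)$, by H\"older continuity. The self-energies add up to at most $R+O(N\log N)$. By \eqref{pos}, uniformly in $b$ and $\X$,
\be\label{Qlow}
Q(b)\ge-R',\qquad R'=R+CN\log N=o(N^2).
\ee

The graph $z=Z(\lambda)$ has $\nu$ measure zero, so $N^{-1}\sum_jb_j^0\delta_{\lambda_j}\to w\beta$. Truncating the kernel and using \eqref{H}, we find that the three terms of $Q(b^0)/N^2$ tend to $\En(\hat w)$, $-2\En(\hat w)$ and $\En(\hat w)$. Thus $Q(b^0)=o(N^2)$.

Since $\tau$ exceeds its term $b^0$, Eqs.~\eqref{split} and \eqref{Qlow} give
\[
\Big\langle\exp\Big(N\sum_j|\Xi_j|\,|b_j-b^0_j|\Big)\Big\rangle\le2^N\e^{[Q(b^0)+R']/2}.
\]
By Jensen's inequality, $N^{-1}\sum_j|\Xi_j|\,|\av{b_j}-b_j^0|\to0$. The fraction of indices with $|\Xi_j|\le\epsilon$ is asymptotically $O(\epsilon)$. Hence $N^{-1}\sum_j|\av{b_j}-b_j^0|\to0$, and
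\be\label{blim}
\frac1N\sum_j\av{b_j}\delta_{\lambda_j}\to w\beta
\ee
for every $\X$. These measures have mass at most 1, so we may differentiate in $\X$ in the sense of distributions. Comparing \eqref{exact} with \eqref{dw} proves part (i).

For part (ii), Eq.~\eqref{hirota} with $N+1$ solitons gives
\[
\frac{\av{b_*}}{1-\av{b_*}}=\e^{\xi_*}\Big\langle\exp\sum_jb_j\log A_{*j}\Big\rangle ,
\]
where the average on the right refers to the gas alone. We have $\log A_{*j}=f(p_j)-f(q_j)$ with $f(k)=\log|(k-p_*)/(k-q_*)|$. On the endpoints of $\Gamma$, $f$ agrees with a function in $C_c^1(\mathbb R^2)$. The exponent equals $f\cdot s$ up to a constant. By \eqref{conc} and Jensen's inequality, the logarithm of the average is $\sum_j\av{b_j}\log A_{*j}+O(\sqrt R)$. Dividing by $N$ and using \eqref{blim} gives \eqref{trial}.

\medskip
\paragraph{Fluctuations.}
Let $\mathbb E$ denote the expectation over independent samples. For small $r$, regularity bounds the probability that a given endpoint has another within distance $r$ by $CNr^\gamma$. Hence $\mathbb ER'=O(N\log N)$. By independence,
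\[
\mathbb EQ(b^0)=[N(N-1)-2N^2+N^2]\,\En(\hat w)\le0 .
\]
Define $\omega_N$ by
\be\label{iid}
\log\tau=N\sum_j[\Xi_j]_++\tfrac12N^2\En(\hat w)+\omega_N .
\ee
Equations \eqref{split} and \eqref{Qlow} give
\[
-\tfrac12Q(b^0)\le\omega_N\le N\log2+\tfrac12R' .
\]
Since $Q(b^0)+R'\ge0$, we conclude that $\mathbb E|\omega_N|=O(N\log N)$, uniformly in $\X$.

Let $F(\X)=\mathbb E[\Xi_1]_++\frac12\En(\hat w)$. From \eqref{neg} and $\partial_XZ=1+\varphi\rho$,
\[
\partial_XF=\int2aw\,(\partial_XZ-\varphi\rho)\,\dd\beta=\int2aw\,\dd\beta ,
\]
so that $2\partial_X^2F=\bar u$. Also $u(N\X)=2N^{-2}\partial_X^2\log\tau$. Integrating by parts twice and using \eqref{iid},
\begin{multline*}
\sqrt N\int\psi\,[u(N\X)-\bar u]\,\dd\X\\
=\frac1{\sqrt N}\sum_j\big[H(\lambda_j,z_j)-\mathbb EH\big]
+\frac2{N^{3/2}}\int\psi_{XX}\,\omega_N\,\dd\X .
\end{multline*}
The last term has mean absolute value $O(N^{-1/2}\log N)$, and $H$ is bounded on the support of $\nu$. The classical central limit theorem gives part (iii), which completes the proof of Theorem~3.

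\medskip
\paragraph{Prescribing the DOS.}
Let $\rho_0\in C(\Gamma)$ be such that $1+\varphi\rho_0$ never vanishes and $\bar n=\rho_0/(1+\varphi\rho_0)$ is non-negative, with $S=\int\bar n\,\dd\beta>0$. Choose an even, continuous, compactly supported $\zeta\ge0$ with $\zeta(0)=1$ and $\int\zeta=1/S$. Set
\[
Z_0=\varphi\bar n/(2S),\qquad n_0(\lambda,z)=\bar n(\lambda)\,\zeta\big(z-Z_0(\lambda)\big).
\]
Then $\nu$ has mass 1, and $Z_0$ solves \eqref{fix} at $\X=0$. At that point $n=\bar n$, $1^\dr=1+\varphi\rho_0$ and $\rho=\rho_0$.

Taking $\rho_0=\epsilon$ with $\epsilon$ small realizes the gas of the second example. Equation \eqref{fold} follows by integrating $\log A=-\int_q^p2a\,(a^2-k^2)^{-1}\dd k$ over $1\le a\le2$.

Now add to $\Gamma$ a short arc of nested pairs $(q-r,p+r)$, $0\le r\le r_0$, on which \eqref{fold} is negative. On this arc take $\dd\beta=\dd r$ and $\rho_0=-\epsilon'$. For small $\epsilon'>0$, the function $1+\varphi\rho_0$ has the sign of $\rho_0$ on both components, so $\bar n>0$. By Theorem~3, the corresponding regular $N$-soliton solutions have a limiting DOS that is negative on this arc for $\X$ near 0.

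\end{document}
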